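\documentclass{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\locus}{loc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bs}{Bs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Divisors on Fano manifolds of large index]{Lines and singularities of divisors on Fano manifolds of large index}
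\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $X$ be a Fano manifold of dimension $n$ with $-K_X=iH$, where $H$ is only assumed to be ample. We use short chains of lines to control the singularities of divisors at all points of $X$. The basic result is a sharp analogue of Zak's theorem on tangencies that needs no embedding. For $3i>2n+2$ we deduce that every member of $|H|$ is a normal variety with canonical singularities, and we find the optimal bound for its multiplicities. For $4i>3n+2$ we show that $h^0(X,H)\le 2n+2-i$, with equality exactly for complete intersections of quadrics. This last range cannot be enlarged.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since Nadel's work \cite{Nadel91}, chains of rational curves have served to bound the multiplicity of a divisor at a \emph{general} point of a Fano manifold. Hwang and Kebekus \cite{HK} made this effective in many cases. For instance, if $X$ has dimension $n$ and $-K_X=iH$, with $H$ very ample and $3i>2n+1$, they show that hyperplane sections have multiplicity at most two at a general point. Their proof rests on Zak's results on subvarieties of projective space \cite{Zak93}.

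For classification one needs to control \emph{all} points, and one cannot assume that $H$ is very ample. The work of Fujita \cite{Fujita90} and Mukai \cite{Mukai89} on coindex $c=n+1-i\le 3$ proceeds by cutting $X$ with members of $|H|$, and the good divisor problem asks whether $|H|$ has a member with mild singularities. The answer is affirmative for $c\le 3$, see \cite{Ambro99} and \cite{Mella99}. For $c=4$, Floris \cite{Floris13} proved that a general member has canonical singularities. In another direction, Hwang \cite{Hwang07} bounded log canonical thresholds by degrees on minimal rational curves. On a manifold of Picard number one his bound holds off a subset of codimension two, and on a homogeneous one it holds everywhere.

In this paper the coindex may grow linearly with the dimension. Theorem~\ref{thm:zak} is a version of Zak's theorem on tangencies for abstract Fano manifolds. In essentially the range considered by Hwang and Kebekus, Theorems~\ref{thm:mult} and~\ref{thm:lc} give the optimal bounds for multiplicities and log canonical thresholds at every point. They show that \emph{every} member of $|H|$ has canonical singularities. Theorem~\ref{thm:sections} treats arbitrary linear sections, and Theorem~\ref{thm:h0} uses it to bound $h^0(X,H)$ and to characterize complete intersections of quadrics. Section~\ref{sec:examples} discusses sharpness.

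In analogy with Hartshorne's conjecture, cf.~\cite{IR13}, one may expect that a Fano manifold with $4i>3n+2$ is a weighted complete intersection. Our results agree with this expectation, but we do not prove it. Nor do we prove that $|H|$ is non-empty. For $3i>2n+2$, non-emptiness is all that remains of the problem of finding a canonical member. For $4i>3n+2$, Corollary~\ref{cor:ladder} reduces the existence of smooth ladders to the inequality $h^0(X,H)\ge i$.

\section{Chains joining a point to a subvariety}

\subsection{Setup and definitions}

We work over $\C$ and use the terminology of \cite{K96} for rational curves and that of \cite{K13} for singularities of pairs. The following is in force in the whole paper.

\begin{assumption}\label{ass:main}
  $X$ is a connected projective manifold of dimension $n$, and $-K_X=iH$ for an ample line bundle $H$ and an integer $1\le i\le n$. We set
  $$
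  c:=n+1-i\ge 1 \qquad\text{and}\qquad \delta:=2i-n .
  $$
\end{assumption}

By the theorem of Kobayashi and Ochiai, the condition $i\le n$ only excludes $(\P_n,\cO(1))$.

\begin{defn}
  The \emph{degree} of a curve is its intersection number with $H$, and a \emph{line} is a rational curve of degree one. A \emph{chain} is an effective $1$-cycle with connected support and rational components. For $x\in X$, the union of all lines through $x$ is denoted by $\locus(x)$.
\end{defn}

Lines need not be smooth. They cannot break, so $\locus(x)$ is closed.

\subsection{The degree of a connecting chain}

The tool used in all our proofs is the following estimate.

\begin{prop}\label{prop:chain}
  Let $W\subset X$ be an irreducible subvariety of codimension $e$, and let $y\in X\setminus W$. Then there is a chain of degree at most $(n+e)/i$ that contains $y$ and meets $W$.
\end{prop}

\begin{rem}
  The proof takes place in a space of based quasimaps. For flag manifolds these are the Zastava spaces of \cite{FM99}. On an arbitrary Fano manifold, their boundary strata have small dimension when the base point is very general. This observation, which we use in Step~3, is due to \cite[sect.~3]{OpenAI26}, where it gives the positivity of point descendants. We combine it with the collision of two marked points. For other sharp forms of Bend-and-Break, see \cite{JLR25}.
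\end{rem}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
  Embed $X\subset\P_N$ by a multiple $mH$, and let $\hat X\subset\C^{N+1}$ be the affine cone. By Fact~\ref{fact:free} below, there is a point $o\notin W\cup\{y\}$ such that all rational curves through $o$ are free. Fix a non-zero vector $\hat o$ over $o$.

  \subsubsection*{Step 1: A cone of curves}
  For $d\ge 0$, let $Z_d$ be the variety of polynomial maps
  $$
  F:\C\to\hat X\setminus\{0\},\qquad F(u)=\hat o\,u^{md}+\text{terms of lower degree}.
  $$
  It is locally closed in the affine space $A$ of all $\C^{N+1}$-valued polynomials with this leading term. Its points correspond to the morphisms $f:\P_1\to X$ of degree $d$ with $f(\infty)=o$. These are free or constant, so $Z_d$ is empty or of pure dimension $id$.

  Choose a smooth point $w\in W$. By Fact~\ref{fact:free} there are $d$ and $F_0\in Z_d$ with $f_0(0)=y$ and $f_0(1)=w$. Let $T^\circ$ be an irreducible component through $(F_0,1)$ of
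  $$
  \{(F,t)\in Z_d\times\C^* \,:\, f(0)=y,\ f(t)\in W\},
  $$
  and let $T$ be its closure in $A\times\C$. Near $(F_0,1)$ we have imposed $n+e$ equations. Hence $\dim T\ge id+1-n-e$.

  The group $\C^*$ acts by
  $$
  \lambda\cdot(F(u),t)=(\lambda^{md}F(u/\lambda),\,\lambda t).
  $$
  Being connected, it preserves $T$. Letting $\lambda\to 0$, we see that $(\hat o\,u^{md},0)\in T$. The set $T_0:=T\cap\{t=0\}$ is therefore not empty, and
  \begin{equation}\label{eq:lower}
    \dim T_0\ge id-n-e .
  \end{equation}

  \subsubsection*{Step 2: The points of $T_0$}
  \begin{claim}\label{claim:limit}
    If $(F,0)\in T_0$, then $F=P^mG$, where $G\in Z_{d'}$ for some $d'\le d$ and $P$ is monic of degree $d-d'$. The order of $P$ at $u=0$ is the degree of a chain that contains $y$ and meets $W$.
  \end{claim}

  To see this, choose an arc $s\mapsto(F_s,t_s)$ from a disk $\Delta$ to $T$ that sends $0$ to $(F,0)$ and all other points to $T^\circ$. It defines a meromorphic map $\P_1\times\Delta\dashrightarrow X$ whose base points are the points $(p,0)$ with $F(p)=0$. Resolve the base ideal by a sequence of point blow-ups $\sigma:S\to\P_1\times\Delta$, and let $\phi:S\to X$ be the resulting morphism. Then
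  $$
  \phi^*(mH)=\sigma^*\cO(md)-\sum_p E_p ,
  $$
  where $E_p$ is effective and supported on the tree of rational curves $\sigma^{-1}(p,0)$.

  Write the central fiber of $S$ as $C+\sum_p\Gamma_p$, where $C$ is the strict transform of $\P_1\times\{0\}$ and $\Gamma_p$ has support $\sigma^{-1}(p,0)$. The order of vanishing of $F$ at $p$ is $E_p\cdot C$. Since $E_p$ has degree zero on the central fiber,
  $$
  E_p\cdot C=-E_p\cdot\Gamma_p=m\,(H\cdot\phi_*\Gamma_p).
  $$
  This gives the factorization, with $P=\prod_p(u-p)^{H\cdot\phi_*\Gamma_p}$.

  The strict transforms of the sections $u=0$ and $u=t_s$ both meet $\sigma^{-1}(0,0)$. The first is mapped to $y$ and the second into $W$. As $y\notin W$, the connected set $\sigma^{-1}(0,0)$ is not mapped to a point. So $\phi_*\Gamma_0$ is a chain as required, and the claim is shown.

  \subsubsection*{Step 3: Counting dimensions}
  Let $b$ be the least degree of a chain that contains $y$ and meets $W$. By Claim~\ref{claim:limit}, each point of $T_0$ is given by an element of $Z_{d'}$ for some $d'\le d-b$, together with a monic polynomial of degree $d-b-d'$. Consequently,
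  $$
  \dim T_0\le\max_{0\le d'\le d-b}\,(id'+d-b-d')=i(d-b).
  $$
  Comparison with \eqref{eq:lower} yields $ib\le n+e$.
\end{proof}

\begin{cor}\label{cor:line}
  Let $W\subset X$ be a subvariety of codimension $e<\delta$. Then every point of $X\setminus W$ lies on a line that meets $W$.
\end{cor}

\begin{proof}
  We have $n+e<2i$, so the chain has degree one.
\end{proof}

\section{Statement of the main results}

\subsection{Singularities of divisors}

We keep Assumption~\ref{ass:main}. In the next three statements, $D$ is an arbitrary effective $\Q$-divisor that is numerically equivalent to $H$.

\begin{thm}\label{thm:zak}
  The closed set $\{x\in X:\mult_xD>1\}$ has dimension at most $2(n-i)$. In particular, this bounds the dimension of the singular locus of every member of $|H|$.
\end{thm}

\begin{thm}\label{thm:mult}
  Assume that $3i>2n$. Then every point $x\in X$ lies on a rational curve of degree at most $c+1$ that is not contained in $\Supp D$. In particular,
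  $$
  \mult_xD\le c+1\qquad\text{for all }x\in X .
  $$
\end{thm}

\begin{thm}\label{thm:lc}
  If $3i>2n+1$, then the pair $(X,D)$ is log canonical. If $3i>2n+2$, then it is purely log terminal.
\end{thm}

\begin{rem}
  For a hyperplane section of a nondegenerate manifold $X\subset\P_N$, Zak's theorem \cite[chap.~I]{Zak93} bounds the dimension of the singular locus by $N-n-1$. For $\Q$-divisors on a hypersurface, the model for Theorem~\ref{thm:zak} is Pukhlikov's estimate \cite{Puk02}. Both arguments depend on the ambient projective space.
\end{rem}

Recall that the invariant $\alpha(X)$ is the infimum of the log canonical thresholds of all effective $\Q$-divisors that are $\Q$-linearly equivalent to $-K_X$.

\begin{cor}\label{cor:good}
  If $3i>2n+1$, then $\alpha(X)\ge 1/i$, with equality when $|H|\ne\emptyset$. If $3i>2n+2$, then every member of $|H|$ is an irreducible, normal variety with canonical singularities.
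\end{cor}

\begin{proof}
  The first sentence is immediate from Theorem~\ref{thm:lc}. If $S\in|H|$ and $(X,S)$ is purely log terminal, then $S$ is normal and log terminal by adjunction. It is Gorenstein, hence canonical. It is ample, hence connected.
\end{proof}

\subsection{Linear sections}

\begin{notation}\label{not:sections}
  Let $s_1,\ldots,s_k\in H^0(X,H)$ be any linearly independent sections. We write $S_1,\ldots,S_k$ for their divisors and $X_k:=S_1\cap\cdots\cap S_k$ for the scheme-theoretic intersection. For $x\in X$, let $V_x\subset H^0(X,H)$ be the space of sections that vanish to order at least two at $x$.
\end{notation}

\begin{thm}\label{thm:sections}
  With Notation~\ref{not:sections}, the following hold.
  \begin{enumerate}
  \item If $2k\le\delta+1$, then $X_k$ has pure codimension $k$.
  \item If $2k\le\delta-1$, then $X_k$ is integral and normal.
  \item If $2k\le\delta-3$, then $X_k$ is locally factorial and $\Pic(X_k)=H^2(X_k,\Z)=\Z H$.
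  \item If $2k<3i-2n$, then $(X,S_1+\cdots+S_k)$ is divisorially log terminal and $X_k$ has canonical singularities.
  \end{enumerate}
\end{thm}

\begin{thm}\label{thm:h0}
  Assume that $4i>3n+2$. Then $\dim V_x\le c$ for all $x\in X$, and
  $$
  h^0(X,H)\le n+1+c .
  $$
  Equality holds in the last inequality if and only if $|H|$ embeds $X$ as a complete intersection of $c$ quadrics in $\P_{n+c}$.
\end{thm}

Note that $4i>3n+2$ is equivalent to $n\ge 4c-1$, and also to $2c\le\delta-1$.

\begin{cor}\label{cor:ladder}
  Assume that $4i>3n+2$. Then $\dim\Bs|H|\le n+c-h^0(X,H)$. If $h^0(X,H)\ge i$, then successive general members of $|H|$ form a ladder of Fano manifolds
  $$
  X\supset X_1\supset X_2\supset\cdots
  $$
  that descends to dimension $4c-2$.
\end{cor}

\begin{proof}
  Write $h:=h^0(X,H)$. At a base point, the differentials of the sections span a space of dimension at least $h-c$. This bounds the Zariski tangent space of the base scheme and gives the first assertion.

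  It follows that the sections which are singular at some base point form a set of dimension at most $(n+c-h)+c$. If $h\ge i=n+1-c$, this number is less than $h$, because $n\ge 4c-1$. By Bertini's theorem, a general $X_1\in|H|$ is then smooth. We have $-K_{X_1}=(i-1)H$ and $h^0(X_1,H)=h-1$. The coindex is unchanged, so the argument can be repeated as long as the dimension is at least $4c-1$.
\end{proof}

\section{Facts used in the proof of Theorems~\ref{thm:zak}--\ref{thm:h0}}

This section lists the known results on which we rely, in the form in which they are applied.

\subsection{Free curves and lines}

\begin{fact}[{\cite[II.3.5, II.3.11, IV.3.9 and V.2.13]{K96}}]\label{fact:free}
  Every rational curve through a very general point of $X$ is free. Evaluation at a point of $\P_1$ is a smooth morphism on the space of free maps $\P_1\to X$. Every finite subset of $X$ lies on an irreducible rational curve.
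\end{fact}

\begin{fact}[{\cite[II.1, II.7 and IV.2.6]{K96}}]\label{fact:dim}
  Let $x\in X$ be any point, and let $M_d(x)$ be the space of one-pointed stable maps of genus zero and degree $d$ that send the marked point to $x$. Every component of $M_d(x)$ has dimension at least $id-2$. By Bend-and-Break, the lines in an $r$-dimensional component of $M_1(x)$ sweep out a variety of dimension $r+1$.
\end{fact}

\subsection{Log canonical centers}

\begin{fact}[{\cite[sect.~3]{K97}}]\label{fact:mult}
  Let $B$ be an effective $\Q$-divisor on $X$. If $\mult_xB<1$, then $(X,B)$ is Kawamata log terminal near $x$. If $\mult_xB\le 1$, then $(X,B)$ is canonical near $x$.
\end{fact}

\begin{fact}[{\cite[thm.~4.4]{Ambro03}, \cite[thm.~11.1]{Fujino11}}]\label{fact:vanishing}
  Let $(X,B)$ be log canonical, let $W$ be a log canonical center, and let $L$ be a line bundle such that $L-K_X-B$ is ample. Then $H^q(W,L)=0$ for $q>0$, and the restriction $H^0(X,L)\to H^0(W,L)$ is surjective.
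\end{fact}

The following consequence is a standard use of the Hilbert polynomial, cf.~\cite{Ambro99}.

\begin{lem}\label{lem:center}
  Let $(X,B)$ be log canonical, where $B\equiv tH$ and $t<i$. Then every log canonical center $W$ satisfies $\dim W\ge\lceil i-t\rceil-1$.
\end{lem}

\begin{proof}
  Let $l$ be an integer with $0<l<i-t$. Since $H^0(X,-lH)=0$, Fact~\ref{fact:vanishing} gives $\chi(W,-lH)=0$. The Hilbert polynomial of $W$ is non-zero of degree $\dim W$, and we have found $\lceil i-t\rceil-1$ roots.
\end{proof}

\subsection{Lefschetz theorems}

\begin{fact}[{\cite{Wis90}}]\label{fact:pic}
  If $\delta\ge 3$, then $X$ has Picard number one. As the index of $X$ is at most $n+1<2i$, it follows that $\Pic(X)=H^2(X,\Z)=\Z H$.
\end{fact}

\begin{fact}[{\cite[XI.3.14]{SGA2}, \cite[part~II, 1.2]{GM88}}]\label{fact:lefschetz}
  Let $Y$ be a projective variety that is locally a complete intersection. If its singular locus has codimension at least four, then $Y$ is locally factorial. If $\dim Y\ge 4$ and $S\subset Y$ is any ample effective Cartier divisor, then $H^2(Y,\Z)\to H^2(S,\Z)$ is an isomorphism.
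\end{fact}

\begin{fact}[{\cite{FH79}}]\label{fact:FH}
  An unramified morphism from an irreducible projective variety of dimension $n$ to $\P_r$, where $r<2n$, is a closed embedding.
\end{fact}

\section{Proof of Theorems~\ref{thm:zak}--\ref{thm:h0}}

\subsection{Proof of Theorem~\ref{thm:zak}}

Suppose that the set in question has a component $W$ of dimension greater than $2(n-i)=n-\delta$. Choose $y\notin\Supp D$. By Corollary~\ref{cor:line}, there is a line $\ell$ through $y$ that meets $W$ at some point $w$. Since $\ell\not\subset\Supp D$, we obtain
$$
1=D\cdot\ell\ge\mult_wD>1,
$$
which is absurd. \qed

\subsection{Proof of Theorem~\ref{thm:mult}}

The bound on the multiplicity follows from the first assertion by intersecting $D$ with the curve. We construct the curve by smoothing a comb, following the method of \cite{KMM92}.

\subsubsection*{Step 1: Two lines}

Let $y\notin\Supp D$ be a very general point. Since $2n<3i$, Proposition~\ref{prop:chain} gives a chain of degree at most two through $x$ and $y$. If an irreducible rational curve of degree at most two contains both points, we are done, because $c+1\ge 2$.

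Assume that there is no such curve. The chain then consists of a line $\ell$ through $x$ and a free line $\ell_0$ through $y$. Moreover $y\notin\locus(x)$, so Fact~\ref{fact:dim} gives
\begin{equation}\label{eq:lines}
  \dim M_1(x)\le n-2 .
\end{equation}

\subsubsection*{Step 2: The comb}

Mark a point over $x$ on the normalization of $\ell$. Since $\ell_0$ is free, it has small deformations through all points of $\ell$ near a point of $\ell\cap\ell_0$. These are again free and not contained in $\Supp D$. Attach the normalizations of $c$ of them at distinct unmarked points of the normalization of $\ell$. The result is a comb with $c$ teeth, which is a point of $M_{c+1}(x)$.

We count the nearby stable maps in which no node is smoothed. By \eqref{eq:lines}, the marked handle depends on at most $n-2$ parameters. Each tooth contributes one parameter for its point of attachment and, being free, $i-2$ further parameters. The total is at most
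$$
n-2+c(i-1)=i(c+1)-3 .
$$
By Fact~\ref{fact:dim}, every component of $M_{c+1}(x)$ has larger dimension. Hence the comb has a one-parameter deformation in $M_{c+1}(x)$ that smooths at least one node.

In a general member of this deformation, consider the component that carries the marked point. Its image is a rational curve through $x$ of degree at most $c+1$. It specializes to the union of $\ell$ and at least one tooth, and so it is not contained in $\Supp D$. \qed

\subsection{Proof of Theorem~\ref{thm:lc}}

\subsubsection{Log canonicity}

Suppose that the log canonical threshold $t$ of $D$ is less than one, and let $W$ be a log canonical center of $(X,tD)$. Fact~\ref{fact:mult} gives $\mult_xD\ge 1/t>1$ for all $x\in W$. By Lemma~\ref{lem:center} and Theorem~\ref{thm:zak},
$$
i-1\le\dim W\le 2(n-i).
$$
This contradicts $3i>2n+1$.

\subsubsection{Pure log terminality}

Now let $3i>2n+2$. We know that $(X,D)$ is log canonical, and we have to exclude a log canonical center $W$ of codimension at least two. The pair is not canonical at any point of such a center. So $\mult_xD>1$ along $W$, by Fact~\ref{fact:mult}. As before, we get $i-2\le\dim W\le 2(n-i)$, a contradiction. \qed

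\subsection{Proof of Theorem~\ref{thm:sections}}

Let $\Sigma\subset X$ be the closed set of points at which some non-zero linear combination of $s_1,\ldots,s_k$ vanishes to order at least two. Up to scalars, these combinations form a $\P_{k-1}$. Theorem~\ref{thm:zak} therefore gives
\begin{equation}\label{eq:sigma}
  \dim\Sigma\le 2(n-i)+k-1=(n-k)-(\delta-2k+1).
\end{equation}
Outside $\Sigma$, the divisor $S_1+\cdots+S_k$ has simple normal crossings and $X_k$ is smooth.

\subsubsection{Proof of (1)--(3)}

We use induction on $k$, starting with $X_0:=X$. For $k=0$, statements (1) and (2) are trivial and (3) is Fact~\ref{fact:pic}.

Let $k\ge 1$ and $2k\le\delta+1$. By induction, $X_0,\ldots,X_{k-1}$ are integral. For $j<k$, the kernel of $H^0(X_{j-1},H)\to H^0(X_j,H)$ is thus spanned by $s_j$. It follows that $s_k$ does not vanish identically on $X_{k-1}$. This proves (1), and shows that $X_k$ is locally a complete intersection. Kodaira vanishing on $X$ and the restriction sequences now give
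\begin{equation}\label{eq:acm}
  H^q(X_k,lH)=0\qquad\text{for }0<q<n-k\text{ and all }l\in\Z .
\end{equation}

Next let $2k\le\delta-1$. By induction, the divisor class group of $X_{k-1}$ is generated by the ample class $H$. The Weil divisor of $s_k$ on $X_{k-1}$ is therefore prime. Since $X_k$ is Cohen--Macaulay, it is integral. By \eqref{eq:sigma} it is regular in codimension one, hence normal. This is (2).

Finally let $2k\le\delta-3$. By \eqref{eq:sigma}, the singular locus of $X_k$ has codimension at least four. Since $\delta\le n$, we also have $\dim X_{k-1}\ge 4$. Fact~\ref{fact:lefschetz} shows that $X_k$ is locally factorial and that $H^2(X_k,\Z)=\Z H$. By \eqref{eq:acm} and the exponential sequence, $\Pic(X_k)$ injects into this group. This is (3).

\subsubsection{Proof of (4)}

Set $B:=S_1+\cdots+S_k$, and let $t\le 1$ be its log canonical threshold. By Lemma~\ref{lem:center}, every log canonical center $W$ of $(X,tB)$ satisfies
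$$
\dim W\ge i-k-1>2(n-i)+k-1\ge\dim\Sigma .
$$
So $B$ has simple normal crossings at the generic point of $W$. This forces $t=1$ and shows that $(X,B)$ is divisorially log terminal. All $S_j$ are Cartier, so repeated adjunction \cite[sect.~4.2]{K13} shows that $X_k$ is log terminal. As it is Gorenstein, it is canonical. \qed

\subsection{Proof of Theorem~\ref{thm:h0}}

Recall that the hypothesis reads $2c\le\delta-1$.

\subsubsection*{Step 1: The inequalities}

Let $x\in X$ be any point. Corollary~\ref{cor:line}, applied to a prime divisor that misses $x$, shows that there is a line through $x$. By Fact~\ref{fact:dim},
\begin{equation}\label{eq:locus}
  \dim\locus(x)\ge i-1=n-c .
\end{equation}
A section in $V_x$ vanishes on every line through $x$, since it has a double zero on a curve of degree one. On the other hand, Theorem~\ref{thm:sections}(1) says that $c+1$ independent sections have a common zero set of dimension $n-c-1$. Hence $\dim V_x\le c$.

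The space $V_x$ is the kernel of the map that sends a section to its $1$-jet at $x$. The $1$-jets form a space of dimension $n+1$, and so $h^0(X,H)\le n+1+c$.

\subsubsection*{Step 2: The embedding in case of equality}

A complete intersection of $c$ quadrics clearly attains the bound. Assume conversely that $h^0(X,H)=n+1+c$. Then at every point $\dim V_x=c$, and the sections of $H$ generate all $1$-jets. So $|H|$ defines an unramified morphism $X\to\P_{n+c}$. As $c<n$, this is an embedding by Fact~\ref{fact:FH}. Our lines are now lines in the usual sense.

\subsubsection*{Step 3: The intersection with a tangent space}

Fix $x\in X$ and a basis $s_1,\ldots,s_c$ of $V_x$. The scheme $Y:=X_c$ is the intersection of $X$ with its projective tangent space $\P_n$ at $x$. By Theorem~\ref{thm:sections}(2) it is integral of dimension $n-c$. It contains $\locus(x)$, and \eqref{eq:locus} shows that the two agree. Thus $Y\subset\P_n$ is a cone with vertex $x$.

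This cone is locally a complete intersection at its vertex. Its homogeneous ideal is therefore generated by $c$ forms $q_1,\ldots,q_c$. None of them is linear, because the Zariski tangent space of $Y$ at $x$ has dimension $n$. Adjunction in $X$ and in $\P_n$ gives
$$
\cO_Y(c-i)\cong\omega_Y\cong\cO_Y\Bigl(\sum_j\deg q_j-n-1\Bigr).
$$
Hence $\sum_j\deg q_j=2c$, and all $q_j$ are quadrics.

\subsubsection*{Step 4: End of proof}

Let $R:=\bigoplus_lH^0(X,lH)$. By \eqref{eq:acm}, the elements $s_1,\ldots,s_c$ form a regular sequence in $R$, with quotient
$$
\bigoplus_lH^0(Y,lH)=\C[u_0,\ldots,u_n]/(q_1,\ldots,q_c).
$$
So $R$ is generated in degree one and is the homogeneous coordinate ring of $X\subset\P_{n+c}$. Let $I$ be the ideal of $X$. As the sequence is regular, $I/(s_1,\ldots,s_c)I\cong(q_1,\ldots,q_c)$. By Nakayama's lemma, $I$ is generated by $c$ quadrics. \qed

\section{Examples}\label{sec:examples}

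\subsection{Hypersurfaces}

Let $X\subset\P_{n+1}$ be the Fermat hypersurface of degree $c+1$. It has coindex $c$. If $\zeta^{c+1}=-1$, the hyperplane $x_0=\zeta x_1$ cuts out a cone whose vertex has multiplicity $c+1$. Both bounds of Theorem~\ref{thm:mult} are therefore attained for all admissible $n$ and $c$. Thus the bound $2$ of \cite{HK} at a general point has to be replaced by exactly $c+1$ if all points are allowed.

\subsection{Hermitian symmetric spaces}

Each manifold in Table~\ref{tab:hss} has a hyperplane section whose singular locus is the variety in the last column, cf.~\cite{Zak93}. In all cases the bound of Theorem~\ref{thm:zak} is attained.

\begin{table}[ht]
  \small
  \begin{tabular}{ccccc}
    \hline
    $X$ & $n$ & $i$ & $2(n-i)$ & singular locus\\
    \hline
    quadric $Q_n$ & $n$ & $n$ & $0$ & point\\
    $\P_a\times\P_a$ & $2a$ & $a+1$ & $2a-2$ & $\P_{a-1}\times\P_{a-1}$\\
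    $\mathrm{Gr}(2,\C^a)$ & $2a-4$ & $a$ & $2a-8$ & $\mathrm{Gr}(2,\C^{a-2})$\\
    spinor tenfold & $10$ & $8$ & $4$ & $\P_4$\\
    Cayley plane & $16$ & $12$ & $8$ & $Q_8$\\
    \hline
  \end{tabular}
  \medskip
  \caption{Equality in Theorem~\ref{thm:zak}}
  \label{tab:hss}
\end{table}

The quadric $Q_{2k}$ has $\delta=2k$, and it has a section of codimension $k$ that consists of two linear spaces. The range in Theorem~\ref{thm:sections}(2) is thus optimal.

The Grassmannian $\mathrm{Gr}(2,\C^5)$ and the spinor tenfold satisfy $4i=3n+2$. They have $h^0(X,H)=10$ and $16$, whereas $n+1+c=9$ and $14$. So the hypothesis of Theorem~\ref{thm:h0} cannot be relaxed to $4i\ge 3n+2$.

We do not know whether the ranges in Theorem~\ref{thm:lc} are optimal. Its second assertion fails on $\P_a\times\P_a$, where $2i=n+2$.

\subsection{Weighted complete intersections}

Let $r\ge 1$ and $n\ge 8r-1$. Let $X$ be a general intersection of $r$ sextics in the weighted projective space with $n+1-r$ weights $1$, $r$ weights $2$ and $r$ weights $3$. It misses the singular locus of the ambient space and is smooth, with
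$$
c=2r,\qquad H^n=1,\qquad h^0(X,H)=n+1-r,\qquad \dim\Bs|H|=r-1 .
$$
All our results apply to $X$, although the dimension of the base locus can grow linearly with $n$. In the ranges considered here, one therefore cannot reduce to the case where $H$ is very ample, or even base point free.

\end{document}
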